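\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\G}{\mathscr G}
\newcommand{\K}{\mathscr K}
\newcommand{\Pot}{\mathscr V}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Determination of space-time structures from linear waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the determination of a space-time from the response of the linear wave equation near the world line of an observer. Consider a solution of the Einstein-scalar field equations, for example a vacuum metric, and a causal diamond without null cut points. We prove that if the solution is real analytic, or belongs to a residual set of smooth solutions, then the linear response determines it in the diamond up to isometry. The competing space-time need only be smooth, and it may contain unknown matter obeying the dominant energy condition. We need no nonlinear measurements, no linearization stability condition and no smallness assumption. In the proof, the positivity of the energy of gravitational waves takes the place of pseudoconvexity.
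\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $(M,g)$ be a four-dimensional space-time satisfying the Einstein equations
\[
\Ein(g)=T.
\]
An observer moving along a time-like curve from $p_-$ to $p_+$ sends out waves and records what comes back in a thin neighborhood $V$ of the curve. The inverse problem is to find $g$ in the diamond $I(p_-,p_+)$, the region that the waves can reach and return from. In this paper the observer measures only the response of a \emph{linear} scalar wave equation. We show that this determines every real analytic solution of the Einstein-scalar field equations among all smooth space-times satisfying an energy condition (Theorem \ref{main}). We deduce that generic smooth solutions are determined as well (Theorem \ref{generic}). In both results the diamond is assumed to contain no null cut points.

The inverse problem for the Einstein equations was introduced by Kurylev, Lassas, Oksanen and Uhlmann \cite{KLOU}, who recovered the conformal class in the Einstein-scalar field model by the method of \cite{KLU}. Lassas, Uhlmann and Wang \cite{LUW} treated vacuum metrics using electromagnetic sources. Uhlmann and Wang \cite{UW} recovered the isometry class for general source fields, under a microlocal linearization stability condition. These works create artificial point sources through the nonlinear interaction of four waves. They turn to nonlinear effects because the linear problem is open, both for the linearized Einstein equations and for scalar waves, as is pointed out in \cite{KLOU}. The difficulty is that light rays leaving $V$ need not return. The information about the unknown region is then carried only by the smooth part of the Green function.

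For linear waves, the boundary control method \cite{BK} relies on Tataru's unique continuation theorem \cite{Ta}. It was extended by Eskin \cite{Es} to pairs of operators that are both analytic in time. Without analyticity, Alexakis, Feizmohammadi and Oksanen \cite{AFO1,AFO2} recovered potentials and conformal factors under curvature bounds. Oksanen, Rakesh and Salo \cite{ORS} recently proved uniqueness of the metric when one of the two metrics is near the Minkowski metric; see also the counterexamples in \cite{OS}. These results use data on a boundary that surrounds the unknown region. We know of no earlier uniqueness theorem for smooth time-dependent metrics from linear data near one world line.

Riemannian Einstein metrics are automatically analytic, and this underlies the solution of the corresponding elliptic problem in \cite{GS}. Lorentzian Einstein metrics are not. They have the unique continuation property across strongly pseudoconvex hypersurfaces \cite{Al,IK}, but the boundary of $V$ is curved the wrong way. Moreover, Holmgren's theorem fails for smooth linear equations \cite{AB} and for analytic nonlinear systems \cite{Me}. Our main observation is that the linear response supplies the estimate that pseudoconvexity would otherwise provide.

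\section{The main results}\label{sec-main}
Metrics have signature $(-,+,+,+)$ and are time oriented, and $\square_g=\dv_g\nabla$. We write $p\le q$ if $q$ lies in the causal future $J^+(p)$ of $p$. The causal and chronological diamonds are $J(p,q)=J^+(p)\cap J^-(q)$ and $I(p,q)=I^+(p)\cap I^-(q)$. We refer to \cite{BEE} for causality theory.

Fix $L\ge0$ and a real analytic potential $\Pot$ on $\R^L$. For a pair $U=(g,\phi)$ consisting of a metric and an $\R^L$-valued function, put
\begin{equation}\label{eqG}
\G(U)=\Big(\Ein(g)-d\phi\otimes d\phi+\big(\tfrac12|d\phi|_g^2+\Pot(\phi)\big)g,\ \ -2\big(\square_g\phi-\Pot'(\phi)\big)\Big).
\end{equation}
The Einstein-scalar field equations are $\G(U)=0$. For $L=0$ these are the vacuum equations with cosmological constant $\Pot$.

\begin{definition}
We call $U$ a \emph{solution} if $\G(U)=0$. We call $U$ \emph{admissible} if $\G(U)=(T,0)$, where $T$ satisfies the dominant energy condition: $T(v,v')\ge0$ for all future pointing causal vectors $v,v'$.
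\end{definition}

Every solution is admissible. The tensor $T$ represents additional matter, for which no field equation is assumed.

Now we describe the data. Let $(M,g)$ be globally hyperbolic, let $\mu:[-1,1]\to M$ be a smooth future pointing time-like curve, and let $V$ be an open neighborhood of its image. Fix a real constant $m^2$, and let $G^+$ and $G^-$ be the retarded and advanced inverses of $m^2-\square_g$. The source-to-solution map is
\begin{equation}\label{data}
L_Vf=(G^+f)|_V,\qquad f\in C_c^\infty(V).
\end{equation}
We say that $(M,U)$ and $(\tilde M,\tilde U)$ have the \emph{same data} if $V$ is an open subset of both manifolds, $U=\tilde U$ on $V$ with the same time orientation, and $L_V=\tilde L_V$.

The map \eqref{data} is part of the linearization of the measurements in \cite{KLOU} and \cite[Section 8]{UW}, whenever the model contains a further scalar field of mass $m$ with zero background value. The linearized equation for that field decouples, and the linearized conservation law does not restrict its source.

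Let $-1<s_-<s_+<1$ and $p_\pm=\mu(s_\pm)$. On $(M,g)$, but not on the competing space-time, we assume that
\begin{equation}\tag{A1}\label{A1}
\text{no null geodesic segment in $J(p_-,p_+)$ contains a cut point of one of its endpoints.}
\end{equation}

\begin{theorem}\label{main}
Let $(M,U)$ be a real analytic, globally hyperbolic solution satisfying \eqref{A1}. Let $(\tilde M,\tilde U)$ be globally hyperbolic, admissible, and of class $C^k$ with $300\le k\le\infty$. If the two have the same data, then there is a diffeomorphism
\[
\Phi:I_g(p_-,p_+)\to I_{\tilde g}(p_-,p_+),
\]
equal to the identity near $\mu$, such that $\Phi^*\tilde g=g$ and $\Phi^*\tilde\phi=\phi$.
\end{theorem}

The theorem applies, for instance, to diamonds satisfying \eqref{A1} in the Kerr, de Sitter and Kasner space-times. The simplest case is a rigidity statement in the spirit of the positive mass theorem.

\begin{cor}
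Let $(\tilde M,\tilde g)$ be smooth and globally hyperbolic, and suppose that $\Ein(\tilde g)$ satisfies the dominant energy condition. If its data near a world line are those of Minkowski space, then the diamond $I_{\tilde g}(p_-,p_+)$ is isometric to a Minkowski diamond.
\end{cor}

The metric on $V$ alone would not suffice here, since a spherical shell of matter is flat inside.

Because the competitor in Theorem \ref{main} needs only finite regularity, analyticity can be traded for genericity. Let $\Sigma$ be a compact connected real analytic $3$-manifold with nonempty boundary. Let $M_0=[0,1]\times\Sigma$, with first coordinate $t$, and fix $\mu$, $V$ and $p_\pm$ in its interior. We call a metric on $M_0$ \emph{adapted} if
\begin{itemize}
\item $dt$ is time-like and $\mu$ is future pointing time-like;
\item the lateral boundary $[0,1]\times\p\Sigma$ is space-like, with future pointing vectors pointing outward.
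\end{itemize}
The interior of $M_0$ is then globally hyperbolic. Let $\mathscr X$ be the set of smooth solutions on $M_0$ whose metric is adapted and satisfies \eqref{A1}. These conditions are open, so $\mathscr X$ is a Baire space in the $C^\infty$ topology.

\begin{theorem}\label{generic}
There is a residual set $\mathscr R\subset\mathscr X$ with the following property. If $U\in\mathscr R$, and $\tilde U$ is any smooth admissible pair on $M_0$ with adapted metric and the same data as $U$, then the conclusion of Theorem \ref{main} holds.
\end{theorem}

\begin{remark}
We do not prove uniqueness for every smooth solution. Nor do we treat the problem in which only the two gravitational polarizations are measured and no scalar wave is available.
\end{remark}

Both theorems rest on the following local result. Near a point of the diagonal, the kernel of $G^+$ depends only on the metric near that point, so hypothesis (3) is local.

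\begin{theorem}\label{local}
In a neighborhood of a point $p$, let $U$ be a real analytic solution and let $\tilde U$ be admissible of class $C^{250}$. Let $O=\{F<0\}$, where $F$ is smooth, $F(p)=0$ and $dF(p)$ is space-like. Suppose that
\begin{enumerate}
\item $\tilde U=U$ on $O$;
\item $(\tilde g-g)(N,\cdot)=0$ for a smooth $g$-geodesic vector field $N$ with $NF(p)\ne0$;
\item the kernels of $G^+$ and $\tilde G^+$ agree on $O\times O$ near $(p,p)$.
\end{enumerate}
Then $\tilde U=U$ near $p$.
\end{theorem}

Hypothesis (2) only fixes the gauge. The proof has three parts.

\emph{(1) What the linear data measure: Sections \ref{sec-exp} and \ref{sec-ineq}.} We probe the difference $w=\tilde U-U$ with two real exponential waves, whose product decays like $e^{-2\tau x}$ into the unknown region. To first order in $w$, the response is the pairing of $w$ with the stress-energy tensor $Z$ of the two waves. We solve the linearized Einstein equations with source $Z$, and the field equations turn this pairing into a weighted \emph{energy} of $w$ and of the additional matter. Real exponential probes recall the enclosure method \cite{Ik}, and exponentially accurate analytic WKB solutions were used for inverse problems in \cite{KSU}. The passage from a linear pairing to a quadratic energy is modeled on the second order obstructions to linearization stability \cite{BD,FM,Mo}.

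\emph{(2) Positivity and unique continuation: Section \ref{sec-local}.} At high frequency this energy is positive modulo gauge. This is the effect computed by Isaacson \cite{Is} and Choquet-Bruhat \cite{CB}; see \cite{HL} for a survey. Equality of the data therefore forces $e^{-\tau x}w$ to live at frequencies $O(\tau)$. At those frequencies a Carleman estimate holds across every time-like hypersurface, and it gives $w=0$.

\emph{(3) The global results: Sections \ref{sec-global} and \ref{sec-generic}.} We sweep out the diamond by time-like hypersurfaces and then apply Baire's theorem. The idea of passing from analytic to generic metrics goes back to Stefanov and Uhlmann \cite{SU}.

\section{Exponential solutions of the linearized equations}\label{sec-exp}
In Sections \ref{sec-exp}--\ref{sec-local} we assume the hypotheses of Theorem \ref{local} and write $w=(h,\psi)=\tilde U-U$.

\subsection{Coordinates}
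Take normal coordinates $(t',x',y)$ at $p$ in which $dF(p)$ is a positive multiple of $dx'$, and put $Y=(t',y)$. By the Cauchy-Kovalevskaya theorem there are analytic solutions $u_\pm$ of $|du_\pm|_g^2=0$ with
\[
u_\pm|_{x'=0}=t'\pm C_1|Y|^2,\qquad du_\pm(p)=dt'\pm dx'.
\]
Set $t=(u_++u_-)/2$ and $x=(u_+-u_-)/2$. Then $x=C_1|Y|^2+x'(1+O(|Y|+|x'|))$, while $x'\ge-C|Y|^2$ outside $O$. We take $C_1$ large and use $z=(t,x,y)$ as coordinates. After changing the sign of $N$ if necessary, we have near the origin
\begin{equation}\label{coord}
g(0)=\eta,\qquad |d(t\pm x)|_g^2=0,\qquad Nx>0,\qquad \{x<c_0|z|^2\}\subset O.
\end{equation}
Here $\eta=-dt^2+dx^2+dy^2$ and $c_0>0$.

We extend all fields from a small ball to $\R^4$, so that $g$ and $\tilde g$ are uniformly close to $\eta$ and equal to $\eta$ outside a compact set. This does not change the Green kernels near $(0,0)$. We write $B_r$ for the ball of radius $r$ about the origin.

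\subsection{The linearized operator}
Let $E$ be the linearization of $\G$ at $U$. For a one-form $\xi$ put
\[
(K\xi)_{\alpha\beta}=\nabla_\alpha\xi_\beta+\nabla_\beta\xi_\alpha,\qquad \K\xi=\big(K\xi,\ g(\xi,d\phi)\big).
\]
With $\bar h=h-\frac12(\tr_gh)g$ and $\omega(h)=\dv\bar h$, we have
\begin{equation}\label{eqE}
E(h,\psi)=\Big(-\tfrac12\square\bar h+\tfrac12\overline{K\omega(h)},\ -2\square\psi\Big)+\text{terms of order at most one}.
\end{equation}
The map $-\G$ is the Euler-Lagrange expression of the action $\int(R-|d\phi|^2-2\Pot)\,dV$. Since $\G(U)=0$, the operator $E$ is formally self-adjoint for the pairing $\int(h\cdot h'+\psi\cdot\psi')\,dV$, and $E\K=0$. Taking adjoints, we see that every $(f,f')$ in the range of $E$ satisfies
\begin{equation}\label{bianchi}
2\dv f=f'\cdot d\phi.
\end{equation}

\begin{lemma}\label{probes}
There are $r_1,c_1>0$ such that for all large $\tau$ there are real fields
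\[
e_\pm=e^{\pm\tau t-\tau x}a_\pm,\qquad X=e^{-2\tau x}A
\]
on $B_{r_1}$, with $a_\pm$ and $A$ bounded in every $C^j$ uniformly in $\tau$, which satisfy
\begin{gather}
(\square-m^2)e_\pm=e^{\pm\tau t-\tau x}O(e^{-c_1\tau}),\qquad a_\pm=1+O(|z|+\tau^{-1}),\label{wkb}\\
EX=(Z,0)+e^{-2\tau x}O(e^{-c_1\tau}),\qquad A=(\tfrac12dt^2,0)+O(|z|+\tau^{-1}).\label{eqX}
\end{gather}
Here
\[
Z=\tfrac12(de_+\otimes de_-+de_-\otimes de_+)-\tfrac12\big(g(de_+,de_-)+m^2e_+e_-\big)g.
\]
\end{lemma}

\begin{proof}
The phases $\pm t-x$ are analytic solutions of the eikonal equation. We solve the transport equations for $a_\pm\sim\sum_j\tau^{-j}a_{\pm,j}$, with $a_\pm=1$ on $\{x=0\}$. By the analytic WKB theorem \cite[Th\'eor\`eme 9.3]{Sj}, the coefficients are holomorphic in a fixed complex ball and satisfy $|a_{\pm,j}|\le C^{j+1}j!$. Summing over $j\le c\tau$ gives \eqref{wkb} in a complex ball. There $\tau^{-2}e^{2\tau x}Z$ is holomorphic and bounded, and
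\[
Z=-\tau^2e^{-2\tau x}\big(dy^2+O(|z|+\tau^{-1})\big),\qquad \dv Z=e^{-2\tau x}O(e^{-c\tau}).
\]
The second relation holds because $2\dv Z=(\square-m^2)e_+\,de_-+(\square-m^2)e_-\,de_+$.

Let $E_r$ be $E$ with the term $\frac12\overline{K\omega(h)}$ removed. Then
\[
e^{2\tau x}E_re^{-2\tau x}=\tau^2D_0(1-D),\qquad D_0(h,\psi)=-|dx|_g^2\,(2\bar h,8\psi).
\]
Here $D=\tau^{-1}D_1+\tau^{-2}D_2$, where $D_i$ is an analytic differential operator of order at most $i$. The matrix $D_0$ is invertible because $dx$ is space-like. Cauchy's estimates on $j$ nested balls show that $D^j$ has norm at most $(Cj/\tau)^j$ for $1\le j\le c\tau$, as a map from bounded holomorphic functions on one ball to those on a fixed smaller ball. Hence the Neumann series truncated at $j=\lfloor c\tau\rfloor$ inverts $1-D$ up to an exponentially small error.

This gives $X'=e^{-2\tau x}A'$ with $E_rX'=(Z,0)+e^{-2\tau x}O(e^{-c\tau})$. Up to $O(|z|+\tau^{-1})$, the scalar part of $A'$ vanishes and the trace reversal of its tensor part is $\frac12dy^2$. Thus
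\[
A'=\big(\tfrac12(dt^2-dx^2),0\big)+O(|z|+\tau^{-1}).
\]

Let $\omega$ be the gauge one-form of the tensor part of $X'$. We apply \eqref{bianchi} to $EX'=E_rX'+(\frac12\overline{K\omega},0)$ and obtain
\[
\square\omega+\Ric(\omega)=e^{-2\tau x}O(e^{-c\tau})
\]
in a complex ball. After conjugation this operator is again an invertible multiple of some $1-D$. The identity $1=D^n+\sum_{j<n}D^j(1-D)$, with $n=\lfloor c\tau\rfloor$, shows that $e^{2\tau x}\omega$ is exponentially small. So $X'$ satisfies the equation in \eqref{eqX}. Finally, we set
\[
X=X'-\frac1{8\tau}\K(e^{-2\tau x}dx).
\]
This does not change $EX'$, and it removes the term $-\frac12dx^2$.
\end{proof}

This lemma is the only place in the proof of Theorem \ref{local} where analyticity is essential.

\section{An inequality from the linear data}\label{sec-ineq}
We use the Sobolev norms
\[
\|v\|_l=\|(1-\tau^{-2}\Delta)^{l/2}v\|_{L^2(\R^4)},
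\]
where $\Delta$ is the Euclidean Laplacian. Let $\eps>0$ be small, and let $\chi\in C_c^\infty(B_{3\eps})$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_{2\eps}$. We allow for a change of gauge that depends on $\tau$.

\begin{prop}\label{ineq}
Let $\Theta=\Theta_\tau$ be diffeomorphisms of $\R^4$ that equal the identity outside $B_{2\eps}\cap\{x>-2/\tau\}$ and tend to the identity in $C^3$ as $\tau\to\infty$. Put $w'=\Theta^*\tilde U-U$. Then for large $\tau$,
\begin{equation}\label{eqineq}
\Big|\int\chi\,X\cdot Ew'\,dV\Big|\le C\tau^2\|e^{-\tau x}\chi w'\|_0\,\|e^{-\tau x}\chi w'\|_1+O(e^{-c\tau}).
\end{equation}
The constant $C$ is independent of $\eps$, and $c=c(\eps)>0$.
\end{prop}

\begin{proof}
Write $g'=\Theta^*\tilde g=g+h'$. Let $P=\sqrt{|g|}\,(m^2-\square_g)$, and define $P'$ in the same way from $g'$. Let $G,G'$ be their retarded inverses, so that $G^*,G'^*$ are the advanced inverses. The weighted energy estimate reads
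\begin{equation}\label{energy}
\tau^2\|e^{-\tau t}Gf\|_1\le C\|e^{-\tau t}f\|_0.
\end{equation}
It also holds for $G'$, and for the adjoints with $t$ replaced by $-t$. Put
\[
b(u,v)=\langle(P'-P)u,v\rangle=\int\big(\sqrt{|g'|}g'^{\alpha\beta}-\sqrt{|g|}g^{\alpha\beta}\big)\p_\alpha u\,\p_\beta v+m^2\big(\sqrt{|g'|}-\sqrt{|g|}\big)uv\,dz.
\]
On $B_{3\eps}\cap\supp w'$ we have $x\ge-2/\tau$. On the part of this set where $\chi\neq1$ we have $x\ge4c_0\eps^2$, so terms in which a derivative falls on $\chi$ are exponentially small.

Let $f_\pm=P(\chi e_\pm)$. Then $Gf_+=\chi e_+$ and $G^*f_-=\chi e_-$. The resolvent identity gives
\begin{equation}\label{born}
\langle f_-,(G'-G)f_+\rangle=-b(\chi e_-,\chi e_+)+b\big(\chi e_-,G'(P'-P)\chi e_+\big).
\end{equation}

We first show that the left side is exponentially small. Choose $\theta(x)$ with $\theta=1$ for $x\le c_0\eps^2$ and $\theta=0$ for $x\ge2c_0\eps^2$. Write $f_\pm=f^0_\pm+f^1_\pm$, where $f^0_\pm=\theta[P,\chi]e_\pm$. By \eqref{wkb}, for $\eps$ small compared with $c_1$,
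\[
\|e^{\mp\tau t}f^1_\pm\|_0=O(e^{-c\tau}).
\]
The sources $f^0_\pm$ are supported in $O\setminus B_{2\eps}$, where $\Theta$ is the identity. So hypothesis (3) gives $\langle f^0_-,(G'-G)f^0_+\rangle=0$, and therefore
\[
\langle f_-,(G'-G)f_+\rangle=-b(G'^*f_-^1,\chi e_+)-b(\chi e_--G^*f^1_-,\,G'f_+^1).
\]
The right side is $O(e^{-c\tau})$ by \eqref{energy}, since $e^{-\tau x}$ is bounded on $B_{3\eps}\cap\supp w'$.

Next we estimate the last term in \eqref{born}. By \eqref{energy}, and up to exponentially small errors, it is at most
\[
C\tau^2\|e^{-\tau x}\chi w'\|_0\,\|e^{-\tau t}G'(P'-P)\chi e_+\|_1\le C\|e^{-\tau x}\chi w'\|_0\,\|e^{-\tau t}(P'-P)\chi e_+\|_0.
\]
This is bounded by the right side of \eqref{eqineq}.

Finally, expanding the coefficients of $b$ in $h'$, we get
\[
b(\chi e_-,\chi e_+)=-\int\chi\,h'\cdot Z\,dV+O\big(\tau^2\|e^{-\tau x}\chi w'\|_0^2\big)+O(e^{-c\tau}).
\]
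By \eqref{eqX} and the symmetry of $E$, the integral equals $\int\chi X\cdot Ew'\,dV+O(e^{-c\tau})$.
\end{proof}

\section{Positivity and local uniqueness}\label{sec-local}
We prove Theorem \ref{local} with a convex weight. Let $\beta$ be a large constant and take $3\eps\le1/(4\beta)$. Let $\Psi(x)$ be a smooth function, affine for large $|x|$, such that
\[
\Psi=x-\tfrac12\beta x^2\quad\text{for }|x|\le\frac1{4\beta},\qquad \tfrac12\le\Psi'\le2.
\]
Throughout this section, $\rho$ is a positive multiple of $e^{-\tau\Psi}$, and the multiple may depend on $\tau$.

Constants written $C$ or $c$ are independent of $\beta$, $\eps$ and $\tau$, provided $\eps$ is small and $\tau\ge\tau_0(\beta,\eps)$. Constants implicit in $O(\cdot)$, and rates of exponential decay, may depend on $\beta$ and $\eps$.

\subsection{The energy of high frequency perturbations}
Let $Q_0$ be the quadratic term in the Taylor expansion of the first component of \eqref{eqG} at $(\eta,0)$, with $\Pot=0$. Each term of $Q_0$ contains two derivatives. So for compactly supported $v$,
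\[
-\int Q_0(v)_{tt}\,dz=\int q(\zeta,\hat v(\zeta))\,d\zeta,
\]
where $q(\zeta,\cdot)$ is a Hermitian form with real coefficients that are quadratic in $\zeta$. Let $E_0(\zeta)$ be the principal symbol of $E$ at the origin.

\begin{lemma}\label{positive}
For all $\zeta\in\R^4\setminus0$ and all amplitudes $v=(a,b)$,
\[
c|\zeta|^2|v|^2\le q(\zeta,v)+C|\zeta|^{-2}|E_0(\zeta)v|^2+C\sum_\nu\Big|\sum_\alpha\zeta_\alpha a_{\alpha\nu}\Big|^2.
\]
All norms here are Euclidean.
\end{lemma}

\begin{proof}
By homogeneity and compactness, it suffices to show that $q(\zeta,v)>0$ when $v\ne0$ is real and the last two terms vanish. Note that the last term vanishes on a tensor $a=\zeta\otimes\xi+\xi\otimes\zeta$ only if $\xi=0$. If $\zeta$ is not null, then $E_0(\zeta)v=0$ forces $b=0$ and $a$ to be of this form, so $v=0$.

Let $\zeta$ be null. Then $E_0(\zeta)v=0$ means that $\zeta^\alpha a_{\alpha\nu}=\frac12(\tr a)\zeta_\nu$. The number $q(\zeta,v)$ is a fixed positive multiple of the mean value of $-Q_0(v\cos\zeta\cdot z)_{tt}$. In the Ricci tensor the terms $\p\Gamma$ have mean zero. The quadratic part of the remaining terms $\Gamma\Gamma$ has mean
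\[
-\tfrac18\big(a_{\alpha\nu}a^{\alpha\nu}-\tfrac12(\tr a)^2\big)\,\zeta\otimes\zeta.
\]
The mean of $d\psi\otimes d\psi$ is $\frac12|b|^2\zeta\otimes\zeta$. Both tensors are trace-free.

Complete $\zeta$ to a null frame, and let $a^\perp$ be the restriction of $a$ to the two space-like vectors. The condition on $a$ gives $a_{\alpha\nu}a^{\alpha\nu}-\frac12(\tr a)^2=|a^\perp|^2$. It also shows that $a^\perp=0$ only if $a=\zeta\otimes\xi+\xi\otimes\zeta$ for some $\xi$. So the mean value is
\[
\zeta_t^2\big(\tfrac18|a^\perp|^2+\tfrac12|b|^2\big)>0.\qedhere
\]
\end{proof}

\subsection{Three weighted estimates}
The first estimate makes the nonlinear terms harmless, however many derivatives they contain.

\begin{lemma}\label{small}
Let $f=f_\tau$ be bounded in $C^{200}(\R^4)$. Suppose that $\|\rho f\|_{-2}\le\tau^3$ or $\|\rho f\|_{L^1}\le\tau^3$. Then
\[
|\p^jf|=O(\tau^{-10}\rho^{-\alpha})\qquad\text{for }|j|\le6,\quad \tfrac12\le\alpha\le\tfrac23.
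\]
The same holds with $\rho$ replaced by $\rho^2$ throughout.
\end{lemma}

\begin{proof}
Choose test functions $\theta_j$, supported in the unit ball centered at $(0,-2,0,0)$, such that $\int\theta_j\pi=\p^j\pi(0)$ for all polynomials $\pi$ of degree less than $200$. For $0<r\le1$ and $z'\in\supp\theta_j$ we have $\rho(z+rz')\ge\rho(z)e^{\tau r/2}$. Taylor's formula and the hypothesis give
\begin{align*}
|\p^jf(z)|&\le O(r^{194})+r^{-6}\Big|\int f(z+rz')\theta_j(z')\,dz'\Big|\\
&=O\big(r^{194}+\tau^3r^{-10}\rho(z)^{-1}e^{-\tau r/2}\big).
\end{align*}
If $\rho(z)\ge\tau^{100}$, take $r=\rho(z)^{-1/100}$. If $\tau^{-20}\le\rho(z)\le\tau^{100}$, take $r=\tau^{-1/2}$. If $\rho(z)\le\tau^{-20}$, the claim follows from the $C^{200}$ bound. The same proof works for $\rho^2$.
\end{proof}

The second estimate controls a gauge transformation by its components along $N$.

\begin{lemma}\label{transport}
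For $l\in\{1,-3\}$ and one-forms $\xi$ supported in $B_{3\eps}$,
\[
\|\rho\K\xi\|_{l-2}\le C\|\rho\,(K\xi)(N,\cdot)\|_l.
\]
\end{lemma}

\begin{proof}
We have $\rho\nabla_N\rho^{-1}=\nabla_N+\tau N\Psi$, with $N\Psi\ge c$ near the origin. Pairing with $\rho f$ in the $l$-th inner product gives $\tau\|\rho f\|_l\le C\|\rho\nabla_Nf\|_l$ for large $\tau$, since the commutators are $O(1)$. The same holds with $l-1$ in place of $l$. Because $N$ is geodesic,
\[
(K\xi)(N,N)=2N(\xi(N)),\qquad (K\xi)(N,\cdot)=\nabla_N\xi+d(\xi(N))-\xi(\nabla N).
\]
The first identity bounds $\tau\|\rho\,\xi(N)\|_l$ by the right side of the lemma. The second then bounds $\tau\|\rho\xi\|_{l-1}$, and the lemma follows.
\end{proof}

The third estimate is the Carleman inequality, with the error term that reflects the lack of pseudoconvexity.

\begin{lemma}\label{carleman}
For functions $v\in C_c^\infty(B_{3\eps})$,
\[
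\beta\tau^3\|v\|_0^2\le C\|\rho\,\square(\rho^{-1}v)\|_0^2+C\tau^3\|v\|_1^2.
\]
\end{lemma}

\begin{proof}
The conjugated operator is the sum of the symmetric operator $\square+\tau^2|d\Psi|_g^2$ and the antisymmetric operator $\tau(2\nabla\Psi\cdot\nabla+\square\Psi)$. Integrating the cross term by parts,
\[
\int|\rho\square(\rho^{-1}v)|^2dV\ge\int\Big(-4\tau\nabla^2\Psi(\nabla v,\nabla v)-4\tau^3\nabla^2\Psi(\nabla\Psi,\nabla\Psi)v^2+\tau(\square^2\Psi)v^2\Big)dV.
\]
Now use $-\nabla^2\Psi=\beta\,dx^2-\Psi'\nabla^2x$ and $|dx|_g^2\ge c$.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
Suppose that $0\in\supp w$. We reach a contradiction in five steps.

\smallskip\noindent\textbf{Step 1: An elliptic gauge at high frequency.}
Let $w_0=(h_0,\psi_0)=\chi_0w$, where $\chi_0\in C_c^\infty(B_\eps)$ equals $1$ on $B_{\eps/2}$. Let $K^*$ be the Euclidean adjoint of $K$. The operator $K^*K$ is elliptic. Take a parametrix for it and multiply its kernel by $\vartheta(\tau(z-z'))$, where $\vartheta\in C_c^\infty(B_1)$ equals $1$ near $0$. Call the resulting operator $R$, and put $S=1-K^*KR$.

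In the dilated variable $\tau z$, the operators $\tau^2R$ and $S$ are bounded families of pseudodifferential operators of orders $-2$ and $-\infty$. Their kernels are supported within distance one of the diagonal. Hence the same is true after conjugation by $\rho^\alpha$, $|\alpha|\le1$, with bounds independent of $\beta$ for large $\tau$. Define
\[
\xi=RK^*h_0,\qquad w_1=(h_1,\psi_1)=w_0-\K\xi.
\]
Then $K^*h_1=SK^*h_0$, so
\begin{equation}\label{gauge}
\|\rho K^*h_1\|_0\le C\tau\|\rho w_0\|_{-2},\qquad \|\rho w_1\|_{-2}\le C\|\rho w_0\|_{-2}.
\end{equation}
By hypothesis (2), $(K\xi)(N,\cdot)=-h_1(N,\cdot)$. So Lemma \ref{transport} with $l=1$ gives
\begin{equation}\label{back}
\|\rho w_0\|_{-1}\le C\|\rho w_1\|_1.
\end{equation}

We now fix $\rho=\nu^{-1}e^{-\tau\Psi}$ by the normalization
\begin{equation}\label{normal}
\|\rho w_0\|_{-2}+\|\rho w_1\|_1=1.
\end{equation}
Since $0\in\supp w$, there are test functions of arbitrarily small support about $0$ whose pairing with $w_0$ is not zero. Hence $\nu^{-1}=O(e^{\delta\tau})$ for every $\delta>0$. Exponentially small errors therefore stay exponentially small after this normalization. In particular, $\rho=O(e^{-c\tau})$ on $B_{3\eps}\cap\supp(w-w_0)$, where $x\ge c_0\eps^2/4$.

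\smallskip\noindent\textbf{Step 2: The field equations in the new gauge.}
By Lemma \ref{small}, the fields $w_0$, $\xi$, $w_1$ and their derivatives up to order three are $O(\tau^{-10}\rho^{-\alpha})$ for $\frac12\le\alpha\le\frac23$. Also, $\xi$ is supported within distance $1/\tau$ of $\supp w_0$, and $\xi=O(\tau^{-2})$ in $C^{240}$.

Let $\Theta(z)=z-\xi^\sharp(z)$, $U'=\Theta^*\tilde U$ and $w'=U'-U$. The pair $U'$ is admissible, so $\G(U')=(T',0)$, where $T'$ obeys the dominant energy condition and is bounded in $C^{200}$. By Taylor's formula, $w'-(w-\K\xi)$ is quadratic in $(w,\xi)$ and their derivatives. Consequently, on $B_{3\eps}$,
\begin{equation}\label{close}
\p^j(w'-w_1)=O(\tau^{-20}\rho^{-2\alpha}),\qquad |j|\le2,\quad \tfrac12\le\alpha\le\tfrac23.
\end{equation}
Let $Q$ be the quadratic term in the Taylor expansion of $\G$ at $U$. We estimate quadratic remainders with $\alpha=\frac12$ and cubic ones with $\alpha=\frac23$. This gives, on $B_{3\eps}$,
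\begin{align}
(T',0)&=Ew_1+O(\tau^{-10}\rho^{-1}),\label{lin}\\
(T',0)&=Ew'+Q(w_1)+O(\tau^{-10}\rho^{-2}).\label{quad}
\end{align}

\smallskip\noindent\textbf{Step 3: The energy inequality.}
For $|\sigma|\le1/(2\beta)$ put
\[
\rho_\sigma=\rho\,e^{-\tau\beta(x-\sigma)^2/2},\qquad v_\sigma=\rho_\sigma w_1.
\]
On $B_{3\eps}$, the function $\rho_\sigma$ is a constant multiple of $e^{-\tau_\sigma x}$, where $\tau_\sigma=\tau(1-\beta\sigma)\in[\tau/2,3\tau/2]$. The multiple is at most $\nu^{-1}$. Moreover $\|v_\sigma\|_1\le C$ by \eqref{normal}, and
\begin{equation}\label{superpose}
\int_{|\sigma|\le1/(2\beta)}\rho_\sigma^2\,d\sigma=(1+o(1))\sqrt{\frac{\pi}{\tau\beta}}\;\rho^2\qquad\text{on }B_{3\eps}.
\end{equation}

We apply Proposition \ref{ineq} with parameter $\tau_\sigma$, and insert \eqref{quad} and \eqref{close}. With $A$ as in Lemma \ref{probes}, this yields
\[
\int\chi\rho_\sigma^2\,A\cdot\big((T',0)-Q(w_1)\big)\,dV\le C\tau^2\|v_\sigma\|_0\|v_\sigma\|_1+O(\tau^{-5}).
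\]
By \eqref{eqX} and the dominant energy condition, $A\cdot(T',0)\ge c|T'|$.

In the term with $Q$, we integrate by parts so that each factor carries at most one derivative. We then move $\rho_\sigma$ inside the derivatives and freeze the coefficients at the origin. Terms with at most one derivative on $v_\sigma$ are bounded by $C\tau^2\|v_\sigma\|_0\|v_\sigma\|_1$. Freezing the coefficients costs $C\eps\tau^2\|v_\sigma\|_1^2$. Hence
\begin{equation}\label{energyineq}
c\int\chi\rho_\sigma^2|T'|\,dz+\frac12\int q(\zeta,\hat v_\sigma)\,d\zeta\le C\tau^2\big(\eps\|v_\sigma\|_1^2+\|v_\sigma\|_0\|v_\sigma\|_1\big)+O(\tau^{-5}).
\end{equation}

First we use \eqref{energyineq} to control the matter. The $q$-integral is at most $C\tau^2$ in absolute value. Integrating in $\sigma$, we get $\|\rho^2\chi T'\|_{L^1}=O(\tau^{5/2})$. Lemma \ref{small} with the weight $\rho^2$ then gives $\chi T'=O(\tau^{-10}\rho^{-1})$. By \eqref{lin} and $E\K=0$,
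\begin{equation}\label{almost}
\rho Ew_0=\rho Ew_1=O(\tau^{-10}).
\end{equation}

\smallskip\noindent\textbf{Step 4: The frequency bound.}
We compare $E_0(D)v_\sigma$ with $\rho_\sigma Ew_1$, writing the difference in divergence form. By \eqref{almost},
\[
\|(\tau^2-\Delta)^{-1/2}E_0(D)v_\sigma\|_0\le C\tau\big(\eps\|v_\sigma\|_1+\|v_\sigma\|_0\big)+O(\tau^{-10}).
\]
The Euclidean divergence of the tensor part of $v_\sigma$ has norm at most $C\|\rho_\sigma K^*h_1\|_0+C\tau\|v_\sigma\|_0$.

We integrate the inequality of Lemma \ref{positive} over $|\zeta|\ge\tau$. The frequencies $|\zeta|\le\tau$ contribute at most $C\tau^2\|v_\sigma\|_0^2$ to each integral involved. Then we use \eqref{energyineq}, dropping the nonnegative term with $T'$. For small $\eps$ we obtain
\[
\|v_\sigma\|_1^2\le C\|v_\sigma\|_0^2+C\tau^{-2}\|\rho_\sigma K^*h_1\|_0^2+O(\tau^{-5}).
\]

The left side is comparable to $\int\rho_\sigma^2(|w_1|^2+\tau^{-2}|\p w_1|^2)\,dz$, and likewise for $\rho$. So we may integrate in $\sigma$ using \eqref{superpose}. The factor $\sqrt{\pi/(\tau\beta)}$ appears on both sides and cancels. With \eqref{gauge} we get
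\[
\|\rho w_1\|_1\le C\|\rho w_1\|_0+C\|\rho w_0\|_{-2}+o(1).
\]
We interpolate $\|\rho w_1\|_0$ between the norms of index $1$ and $-2$, and use \eqref{gauge} again. The result is $\|\rho w_1\|_1\le C\|\rho w_0\|_{-2}+o(1)$. Together with \eqref{back} and \eqref{normal}, this gives the frequency bound
\begin{equation}\label{freq}
c\le\|\rho w_0\|_{-2}\le\|\rho w_0\|_{-1}\le C,
\end{equation}
with $c$ and $C$ independent of $\beta$.

\smallskip\noindent\textbf{Step 5: The contradiction.}
Put $\omega_0=\omega(h_0)$. By \eqref{eqE} and \eqref{almost},
\[
\|\rho(\square h_0-K\omega_0)\|_{-3}+\|\rho\,\square\psi_0\|_{-3}=O(\tau).
\]
Since $h_0(N,\cdot)=0$, the expression $(\square h_0)(N,\cdot)$ is of first order in $h_0$. Therefore $\|\rho(K\omega_0)(N,\cdot)\|_{-3}=O(\tau)$. Lemma \ref{transport} with $l=-3$ gives $\|\rho K\omega_0\|_{-5}=O(\tau)$. Thus, with the scalar wave operator acting on each component,
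\begin{equation}\label{wave}
\|\rho\,\square w_0\|_{-5}=O(\tau).
\end{equation}

Let $J$ be a Friedrichs mollifier at scale $1/(\lambda\tau)$, and let $v=J(\rho w_0)$. We have
\[
\|(1-J)\rho w_0\|_{-2}\le C\lambda^{-1}\|\rho w_0\|_{-1}.
\]
By \eqref{freq} we can therefore fix $\lambda$, independently of $\beta$, so that
\[
c\le\|v\|_0\le\|v\|_1\le C.
\]
The commutator $[\rho\,\square\rho^{-1},J]$ is $O(\tau)$ from the norm $\|\cdot\|_{-2}$ to $\|\cdot\|_0$. So \eqref{wave} gives $\|\rho\,\square(\rho^{-1}v)\|_0=O(\tau)$. Lemma \ref{carleman} now yields
\[
c\beta\tau^3\le O(\tau^2)+C\tau^3.
\]
We choose $\beta>C/c$, then $\eps$ small, and let $\tau\to\infty$. This is a contradiction, so $w$ vanishes near $0$. \qed

\section{The inverse problem in the causal diamond}\label{sec-global}
We prove Theorem \ref{main}. Put $\mathbb D=I_g(p_-,p_+)$ and $\tilde{\mathbb D}=I_{\tilde g}(p_-,p_+)$. By a \emph{local isometry} we mean a local diffeomorphism $\Phi$ with $\Phi^*\tilde U=U$. On a connected set, such a map is determined by its germ at one point. Let $\Gamma=G^+-G^-$, and similarly $\tilde\Gamma$. Since $G^-$ is the adjoint of $G^+$, these operators are antisymmetric, and their kernels agree on $V\times V$.

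\smallskip\noindent\textbf{Step 1: An exhaustion of the diamond.}
For $z\in\mathbb D$ define the radar coordinates
\[
s^-(z)=\max\{s:\mu(s)\le z\},\qquad s^+(z)=\min\{s:z\le\mu(s)\}.
\]
Define $\tilde s^\pm$ on $\tilde{\mathbb D}$ in the same way. These functions are continuous. By \eqref{A1}, the functions $s^\pm$ are smooth off $\mu$, with null gradients of the same time orientation. The gradients are not parallel. Otherwise a null geodesic would join two points of $\mu$, and it would contain a cut point. Hence $g(ds^+,ds^-)<0$.

Put $\theta=(s^++s^-)/2$ and $r=(s^+-s^-)/2$. Fix $s_-<a<b<s_+$ and a smooth function $\ell$ on $[a,b]$ that is positive inside, vanishes at the ends, and satisfies $|\ell'|<1$. For $0<\sigma\le1$ let
\[
\Omega_\sigma=\{a<\theta<b,\ r<\sigma\ell(\theta)\}.
\]
These sets are relatively compact in $\mathbb D$, and they cover $\mathbb D$ as $a,b,\ell$ vary. Away from the tips $\mu(a)$ and $\mu(b)$, the boundary of $\Omega_\sigma$ is smooth and time-like, because
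\[
|dr-\sigma\ell'd\theta|_g^2=-\tfrac12(1-\sigma^2\ell'^2)\,g(ds^+,ds^-)>0.
\]

For $z\in\Omega_\sigma$, the null geodesics joining $z$ to $\mu(s^\pm(z))$ lie in $\Omega_\sigma$. In particular, these sets and their intersections are connected.

For small $\sigma$ we have $\Omega_\sigma\subset V$. Suppose that $\Phi:\Omega_\sigma\to\tilde M$ is a local isometry equal to the identity near $\mu$. Then $\Phi$ is the identity near the tips. Since it maps the null geodesics above to null geodesics,
\begin{equation}\label{radar}
s^-(z)\le\tilde s^-(\Phi z)\le\tilde s^+(\Phi z)\le s^+(z).
\end{equation}
So the image of $\Phi$ lies in the compact set $J_{\tilde g}(\mu(a),\mu(b))$.

\smallskip\noindent\textbf{Step 2: Continuation of the data.}
For $f\in C_c^\infty(V)$, the function $\Gamma f-\Phi^*\tilde\Gamma f$ solves the analytic equation $(m^2-\square_g)u=0$ in $\Omega_\sigma$. It vanishes near $\mu$ and near the tips. We apply Holmgren's theorem \cite[Theorem 8.6.5]{Ho} across the hypersurfaces $\p\Omega_{\sigma'}$, $\sigma'<\sigma$, and get
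\begin{equation}\label{holm1}
\Gamma f=\Phi^*\tilde\Gamma f\quad\text{in }\Omega_\sigma,\qquad f\in C_c^\infty(V).
\end{equation}
Now let $f\in C_c^\infty(\Omega_\sigma)$, and let $\Phi_*f$ be its push-forward, obtained by summing over preimages. By \eqref{holm1} and antisymmetry, $\Gamma f-\Phi^*\tilde\Gamma\Phi_*f$ vanishes near $\mu$ and near the tips. A second application of Holmgren's theorem gives
\begin{equation}\label{holm2}
\Gamma f=\Phi^*\tilde\Gamma\Phi_*f\quad\text{in }\Omega_\sigma,\qquad f\in C_c^\infty(\Omega_\sigma).
\end{equation}

\smallskip\noindent\textbf{Step 3: Crossing the boundary.}
Let $p\in\p\Omega_\sigma$ be different from the tips. Choose a time-like geodesic $\gamma:[0,1]\to M$, transversal to $\p\Omega_\sigma$, with $\gamma(1)=p$ and $\gamma([0,1))\subset\Omega_\sigma$. The time-like geodesic $\Phi\circ\gamma$ stays in a compact subset of a globally hyperbolic space-time. It therefore extends past the parameter $1$, together with its parallel frames.

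For $q=\gamma(1-\delta)$ with $\delta$ small, the map
\[
\Phi'=\exp^{\tilde g}_{\Phi q}\circ\, d\Phi_q\circ(\exp^g_q)^{-1}
\]
is thus a diffeomorphism near $p$. By transversality, the geodesics from $q$ to points of $\Omega_\sigma$ near $p$ stay in $\Omega_\sigma$. So $\Phi'=\Phi$ at those points. By the Gauss lemma, $(\Phi'^*\tilde g-g)(N,\cdot)=0$, where $N$ is the unit radial field from $q$. Hence $U$ and $\Phi'^*\tilde U$ satisfy hypotheses (1) and (2) of Theorem \ref{local}, with $O=\Omega_\sigma$.

To check hypothesis (3), let $f$ be supported in $\Omega_\sigma$ near $p$. By \eqref{holm2}, on $\Omega_\sigma$ near $p$ we have
\[
G^+f-\Phi^*\tilde G^+\Phi_*f=G^-f-\Phi^*\tilde G^-\Phi_*f.
\]
The left side is supported in the future of $\supp f$, and the right side in its past. If $\supp f$ is small, strong causality shows that this function is a compactly supported solution of the homogeneous equation. So it vanishes. A partition of unity gives (3).

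Theorem \ref{local} shows that $\Phi'$ is a local isometry near $p$. We take the neighborhoods of the points $p$ to be boxes in a collar of $\p\Omega_\sigma$, so that every component of an overlap meets $\Omega_\sigma$. The extensions then agree on overlaps. By compactness, $\Phi$ extends to $\Omega_{\sigma'}$ for some $\sigma'>\sigma$.

The set of $\sigma$ for which $\Phi$ exists is therefore open, and it is clearly closed under increasing limits. So it contains $\sigma=1$. Varying $a,b,\ell$, we obtain a local isometry $\Phi:\mathbb D\to\tilde{\mathbb D}$, and \eqref{holm1} holds on all of $\mathbb D$.

\smallskip\noindent\textbf{Step 4: The map is bijective.}
We claim that $\tilde s^\pm\circ\Phi=s^\pm$. This is clear on $\mu$. Let $z\notin\mu$, and suppose that $s=\tilde s^+(\Phi z)<s^+(z)$. Then $s>s^-(z)$, since otherwise $\tilde M$ would contain a closed causal curve through $\Phi z$. So $\mu(s)$ is not causally related to $z$, and $\Gamma f(z)=0$ for all $f$ supported near $\mu(s)$.

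On the other hand, $\Phi z$ and $\mu(s)$ lie on a null geodesic of $\tilde M$. Let $u$ be a Gaussian beam \cite{Ra} along this geodesic with $u(\Phi z)=1$. Let $\vartheta$ be a time cutoff that passes from $0$ to $1$ in a thin layer containing $\mu(s)$. Then $f=[m^2-\square_{\tilde g},\vartheta]u$ is supported near $\mu(s)$, and $\tilde\Gamma f(\Phi z)\to1$ as the frequency tends to infinity. This contradicts \eqref{holm1}. The argument for $s^-$ is the same, and the claim follows from \eqref{radar}.

Consequently the preimage of $J_{\tilde g}(\mu(a),\mu(b))$ is the compact set $J_g(\mu(a),\mu(b))$. So $\Phi$ is proper, and hence it is a covering of the connected set $\tilde{\mathbb D}$. The fiber over $\mu(s)$ is $\{s^-=s^+=s\}$, which is a single point. Thus $\Phi$ is a diffeomorphism. \qed

\section{Generic smooth space-times}\label{sec-generic}
We first show that there are enough analytic solutions.

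\begin{lemma}\label{dense}
The solutions that are real analytic in the interior of $M_0$ are dense in $\mathscr X$.
\end{lemma}

\begin{proof}
Let $U\in\mathscr X$, with Cauchy data $d$ on $\{0\}\times\Sigma$. Let $\mathscr C$ be the constraint map. Let $B_d$ be its derivative with respect to the induced metric $\kappa$ and the second fundamental form, with the scalar data held fixed. The formal adjoint $B_d^*$ acts on a function $n$ and a vector field $Y$. Up to invertible algebraic maps, its two components are
\[
\nabla^2n+O(n,Y,\nabla Y)\qquad\text{and}\qquad \mathcal L_Y\kappa+O(n,Y).
\]
By Korn's inequality, $\|B_d^*(n,Y)\|_{L^2}^2$ is coercive on $H^2_0\times H^1_0$ modulo lower order terms.

The equation $B_d^*(n,Y)=0$ expresses the second derivatives of $(n,Y)$ linearly in terms of its first jet. A solution in $H_0^2\times H_0^1$ can be extended by zero across $\p\Sigma$, so it vanishes by uniqueness for ordinary differential equations. Hence $B_dB_d^*$, with Dirichlet conditions, is an invertible elliptic system in the sense of Douglis and Nirenberg.

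Take analytic data $d_j\to d$ in $C^\infty(\Sigma)$. For large $j$, the implicit function theorem and elliptic regularity give solutions of
\[
\mathscr C\big(d_j+B^*_{d_j}(n_j,Y_j)\big)=0,\qquad (n_j,Y_j)\to0\ \text{in }C^\infty(\Sigma).
\]
This is an analytic elliptic system, so $(n_j,Y_j)$ is analytic in the interior of $\Sigma$ \cite{Mor}.

We evolve the corrected data in the wave gauge relative to analytic metrics $g_j\to g$, taking the initial lapse and shift from $g_j$. Note that $U$ is in the wave gauge relative to $g$. By Cauchy stability, the solutions exist on $M_0$ and converge to $U$ in $C^\infty$. The reduced equations form an analytic quasilinear hyperbolic system. For such systems, a smooth solution with analytic Cauchy data is analytic in the domain of determinacy \cite{AM}. So the solutions are analytic in the interior of $M_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
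Let $\mathscr Y_n$ be the set of smooth admissible pairs on $M_0$ that have $C^{301}$ norm at most $n$, and whose metric is nondegenerate and adapted with margin $1/n$. Every competitor lies in $\mathscr Y_n$ for all large $n$. Every sequence in $\mathscr Y_n$ has a subsequence converging in $C^{300}$ to an admissible pair with adapted metric.

Let $U\in\mathscr X$, and let $\tilde U=U$ on $V$. By \eqref{A1}, each $z\in\mathbb D\setminus\mu$ can be written uniquely as $z=\exp^g_{\mu(s^-(z))}\zeta$ with $\zeta$ null and future pointing. Put
\[
\Phi_{U,\tilde U}(z)=\exp^{\tilde g}_{\mu(s^-(z))}\zeta
\]
whenever the right side is defined. This is the only possible candidate for the isometry. We say that $\tilde U$ is \emph{$n$-close} to $U$ if, on the compact set
\[
\{s^-\ge s_-+1/n,\quad s^+\le s_+-1/n,\quad s^+-s^-\ge1/n\},
\]
the map $\Phi=\Phi_{U,\tilde U}$ is defined, takes values in $\tilde{\mathbb D}$, and satisfies
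\[
|\Phi^*\tilde U-U|+|\tilde s^-\circ\Phi-s^-|+|\tilde s^+\circ\Phi-s^+|<1/n.
\]
Let $\mathscr O_n$ be the set of $U\in\mathscr X$ such that every $\tilde U\in\mathscr Y_n$ with the same data as $U$ is $n$-close to $U$.

We claim that each analytic $U\in\mathscr X$ is an interior point of $\mathscr O_n$. If not, there are $U_j\to U$ in $\mathscr X$ and $\tilde U_j\in\mathscr Y_n$ such that $\tilde U_j$ has the same data as $U_j$ but is not $n$-close to it. Passing to a subsequence, $\tilde U_j\to\tilde U$ in $C^{300}$. Green operators depend continuously on the metric, so $\tilde U$ and $U$ have the same data. By Theorem \ref{main}, $\Phi_{U,\tilde U}$ is an isometry of the diamonds that preserves the radar coordinates. Exponential maps and radar coordinates also depend continuously on the metric. Hence $\tilde U_j$ is $n$-close to $U_j$ for large $j$, a contradiction.

By Lemma \ref{dense}, the interior of each $\mathscr O_n$ is dense. So the intersection $\mathscr R$ of these interiors is residual. Let $U\in\mathscr R$, and let $\tilde U$ be a competitor with the same data. Then $\tilde U$ is $n$-close to $U$ for all large $n$. Therefore $\Phi_{U,\tilde U}$ is a local isometry from $\mathbb D\setminus\mu$ to $\tilde{\mathbb D}$ that preserves the radar coordinates. It is the identity near $\mu$, so it extends to $\mathbb D$. The last paragraph of Section \ref{sec-global} shows that it is a diffeomorphism onto $\tilde{\mathbb D}$.
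\end{proof}

\end{document}
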